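\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\I}{\mathfrak I}
\newcommand{\J}{\mathfrak J}
\newcommand{\A}{\mathsf A}
\newcommand{\B}{\mathsf B}
\newcommand{\e}{\mathsf e}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Meq}{\sim_{M}}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\title[The complete classification of sofic shifts]{The complete classification of sofic shifts up to flow equivalence: Geometric and decidable}
\author{Claude}
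\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all sofic shifts, reducible or not, up to flow equivalence. The invariant consists of the Karoubi envelope of the syntactic semigroup and a two-term complex over its integral category ring. The complex is taken up to homotopy equivalences that satisfy a torsion condition and a positivity condition. The classification is geometric: agreement of the invariants produces a finite sequence of moves between labelled graphs presenting the shifts.

We deduce that flow equivalence of sofic shifts is decidable. As an application, we classify the stabilized $C^*$-algebras of sofic shifts with effective groupoids, together with their canonical commutative subalgebras.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Eilers, Restorff, Ruiz and S\o rensen \cite{ERRS} classified the unital graph $C^*$-algebras by supplying three things: a list of moves on graphs, an algebraic invariant detecting when two graphs are related by the moves, and an algorithm for comparing invariants. Their model was the classification of shifts of finite type up to flow equivalence. This was carried out by Parry--Sullivan \cite{PS}, Bowen--Franks \cite{BF} and Franks \cite{Fr} in the irreducible case, and by Huang and Boyle \cite{Hu,Bo,BH} in general. Boyle and Steinberg \cite{BSt} proved decidability.

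The next class after graphs is that of labelled graphs, whose shift spaces are the sofic shifts. Here the corresponding theory has been missing. Flow invariants were found by Fujiwara--Osikawa \cite{FO} and Matsumoto \cite{Ma}, and Costa and Steinberg \cite{CS} showed that the Karoubi envelope of the syntactic semigroup is one. The closest classification results are those of Boyle, Carlsen and Eilers \cite{BCE2}. They reduce certain irreducible sofic shifts, those of point extension type, to shifts of finite type with a free action of a finite group, which are classified by matrices over group rings \cite{BSu,BCE3}. To our knowledge the general problem has remained open, even for irreducible shifts of almost finite type.

In this paper we solve the problem for all sofic shifts, and obtain moves, a complete invariant and an algorithm.

\subsection{Approach}
We present a sofic shift by a graph labelled in the finite category $\K$ of Costa and Steinberg. Its adjacency matrix $\A$ has entries in the category ring $\Z\K$, which takes over the role of the poset block matrices of \cite{BH,ERRS} and of the group rings of \cite{BSu}. The invariant is $1-\A$.

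Two new phenomena arise. First, the labelling is canonical only up to nilpotent errors. These account for an explicit subgroup $\N\subseteq K_1(\Z\K)$, and for a new move which unrolls a loop. Second, the strata of a sofic shift are nested rather than disjoint, so one cannot arrange positivity one diagonal block at a time, as in \cite{Bo}. We treat all strata of positive entropy at once, using vertices with two loops to absorb negative coefficients. This develops a device of Franks \cite{Fr}. The remaining part of the shift is countable, and there we solve a flow problem on a finite graph at each level of a nilpotent filtration.

\subsection{Applications and future work}
The $C^*$-algebra of a sofic shift is a graph algebra, and is therefore covered by \cite{ERRS}. Together with its canonical commutative subalgebra it remembers much more \cite{BC}, and our theorem classifies these pairs. We do not address topological conjugacy. Nor do we prove a strong classification in the sense of \cite{ERRS}: we produce a flow equivalence from an algebraic equivalence, but do not describe the map it induces on the invariant.

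\section{Preliminaries for statement of main theorem}

\subsection{Sofic shifts and label categories}
We refer to \cite{LM} for symbolic dynamics. Shift spaces are two-sided and nonempty. They are \emph{flow equivalent} if their suspensions are homeomorphic by a map preserving the direction of the flow. In particular, a shift is flow equivalent to its return map on a clopen set meeting every orbit.

Let $Y$ be a shift space. Identify two nonempty words if either can replace the other in every context without affecting membership in the language of $Y$. The quotient is the \emph{syntactic semigroup} $S(Y)$, and $[w]$ denotes the class of $w$. The words outside the language form a zero, which we adjoin if there are none. The shift is \emph{sofic} exactly when $S(Y)$ is finite.

Arrows are composed from left to right.

\begin{definition}
A \emph{label category} is a finite category $\K$ with zero arrows in which identities are nonzero, distinct objects are nonisomorphic, and every nonzero idempotent $f$ \emph{splits through} an object $e$, meaning that $f=pq$ with $qp=1_e$.
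\end{definition}

In this situation $e$ is a \emph{retract} of the object on which $f$ acts. The retract relation is a partial order. We write $s^\omega$ for the idempotent power of an endomorphism $s$. By Ramsey's theorem, every sufficiently long product in a finite semigroup or category has a block of consecutive factors whose product is idempotent, possibly zero.

For sofic $Y$, consider the category whose objects are the nonzero idempotents of $S(Y)$ and whose arrows from $e$ to $f$ are the elements of $eS(Y)f$. We fix an equivalence with a skeleton $\K(Y)$, which is a label category.

Let $R=\Z\K$ be the free abelian group on the nonzero arrows. The product is composition where this is defined and nonzero, and is $0$ otherwise. For an endomorphism $s$ of an object $e$, put
\[
\nu(s)=1_e-s(1_e-s^\omega).
\]
This is a unit of $1_eR1_e$, since $s(1_e-s^\omega)$ is nilpotent. It equals $1_e$ if $s$ is invertible. Let $\N\subseteq K_1(R)$ be the subgroup generated by the classes $[\nu(s)]$.

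\subsection{Graphs and their matrices}
Each index $i$ of a matrix carries an object $o(i)$, and the $(i,j)$ entry lies in $1_{o(i)}R1_{o(j)}$. Matrices act on row vectors. We write $a\e_{ij}$ for the matrix with the single entry $a$, and call a matrix \emph{nonnegative} if all arrows have nonnegative coefficients in it.

A \emph{$\K$-graph} $E$ is a finite directed graph with an object $o(v)$ at each vertex and an arrow $o(v)\to o(w)$ labelling each edge from $v$ to $w$. Edges with label zero are discarded. The label of a path is the product of the labels of its edges. Summing labels gives the adjacency matrix $\A_E$, and we put $\B_E=1-\A_E$. Let $X_E$ be the shift of bi-infinite paths all of whose finite subpaths have nonzero label.

A closed path with label $s$ gives a periodic orbit of $X_E$ exactly when $s^\omega\ne0$. The \emph{type} of this orbit is the object through which $s^\omega$ splits.

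\begin{definition}
The $\K$-graph $E$ is \emph{complete} if
\begin{enumerate}
\item every object is the type of a periodic orbit, and
\item whenever nonzero idempotents $f$ and $g$ label closed paths at $v$ and $w$, every nonzero arrow $a=fag$ labels a path from $v$ to $w$.
\end{enumerate}
An object is \emph{cyclic} if it is the type of exactly one periodic orbit.
\end{definition}

Given a complete graph, let $\I\subseteq R$ be spanned by the arrows that factor through a noncyclic object. Let $\J\supseteq\I$ be spanned by all arrows except the automorphisms of cyclic objects. Write $G_e$ for the automorphism group of $e$.

\begin{lemma}\label{lem:basic}
Let $E$ be complete.
\begin{enumerate}
\item Suppose $f$ labels a closed path at $v$ and splits through a retract $e$ of $e'$. Then there are closed paths at $v$ with label $f$ containing arbitrarily long pieces of any given periodic orbit of type $e'$.
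\item Proper retracts are noncyclic.
\item $\I$ and $\J$ are ideals, $R=\J\oplus\prod_{e\text{ cyclic}}\Z G_e$, and $\J^k\subseteq\I$ for large $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $f=pq$, and let $\mu$ be a closed path on the given orbit with idempotent label $p'q'$, split through $e'$. Choose $\iota\colon e\to e'$ and $\pi$ with $\iota\pi=1_e$. Follow a path labelled $p\iota q'$, then a power of $\mu$, then a path labelled $p'\pi q$. This proves (1). If $e$ is cyclic, all these closed paths run along one periodic orbit. It must then be the given orbit, so $e=e'$. This proves (2).

By (2), a product is an automorphism of a cyclic object only if all its factors are, so $\J$ is an ideal. A long product of arrows in $\J$ contains an idempotent in $\J$. This is zero or, by (2), splits through a noncyclic object.
\end{proof}

It also follows from (2) that the orbit of a cyclic type $e$ runs only through vertices with object $e$, along edges labelled in $G_e$.

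\subsection{The graph of a sofic shift}
A \emph{window rule} of length $m$ for $Y$ assigns to each word of length $m$ over the alphabet a nonempty interval of positions, its \emph{window}, on which the subword has idempotent class. The class may be zero. We require that in each word of length $m+1$, neither endpoint of the window of the suffix lies to the left of the corresponding endpoint for the prefix. Rules exist for large $m$: take the idempotent subword starting furthest to the right, and the shortest one among those.

For windows $W\le W'$ in a word, compared endpointwise, let $[W,W']$ be the class of the subword from the start of $W$ to the end of $W'$. Since windows are idempotent,
\begin{equation}\label{eq:windows}
[W,W'][W',W'']=[W,W'']\qquad(W\le W'\le W'').
\end{equation}
Form the graph whose vertices and edges are the words of length $m$ and $m+1$. The object at a vertex is the class of its window, and an edge has the label $[W,W']$ determined by its prefix and suffix. Discard the vertices with zero object, and pass to the skeleton. We obtain a $\K(Y)$-graph $E_Y$. By \eqref{eq:windows}, $X_{E_Y}$ is conjugate to $Y$. We show in Lemma~\ref{lem:complete} that $E_Y$ is complete.

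\subsection{Moves on graphs}
\begin{definition}[Move (R): Reduction]
Let $v$ be a vertex without loops. Remove $v$, and replace each path of length two through $v$ by an edge with the same label.
\end{definition}

\begin{definition}[Move (U): Unrolling a loop]
Let $\ell$ be a loop at $v$ with noninvertible label $s$, and let $f=s^k$ be idempotent. Delete $\ell$, and replace every other edge $v\to w$, with label $a$ say, by edges labelled $a,sa,\dots,s^{k-1}a$. If $f\ne0$, split $f=pq$ through an object $e$ and add a vertex $v'$ with object $e$. Add an edge $v\to v'$ labelled $p$, a loop at $v'$ labelled $qsp$, and an edge $v'\to w$ labelled $qa$ for each edge $v\to w$ as above.
\end{definition}

Reversing all edges and arrows gives the \emph{mirror image} of a move or a statement. \emph{Move equivalence} $\Meq$ is the equivalence relation generated by (R), (U), the mirror image of (U), and isomorphism of $\K$-graphs.

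\subsection{Equivalence of matrices}
We regard a square matrix as a two-term complex of projective modules. A chain map $\phi\colon B\to B'$ is thus a pair $(\phi_1,\phi_0)$ with $B\phi_0=\phi_1B'$. The maps homotopic to it are the pairs $(\phi_1+Bk,\phi_0+kB')$. We call $\phi$ an \emph{equivalence} if it is a homotopy equivalence. This happens exactly when its cone is split exact, that is, when there is an invertible matrix
\[
W_\phi=\mat{B}{\phi_1}{-\sigma}{h}\qquad\text{with}\qquad \sigma\phi_0+hB'=1.
\]
The \emph{torsion} of $\phi$ is $\tau(\phi)=[W_\phi]\in K_1(R)$. Changing $(\sigma,h)$, applying a homotopy, or adding identity blocks to $B$ or $B'$ changes $W_\phi$ only by elementary operations and stabilization. For an isomorphism, $\tau(\phi)=[\phi_1\phi_0^{-1}]$. The identity
\begin{equation}\label{eq:stable}
W_\phi\mat1{-\phi_0}0{B'}=\mat B0{-\sigma}1
\end{equation}
shows that every equivalence is represented by an isomorphism $B\oplus1\to1\oplus B'$. Consequently $\tau$ is additive under composition.

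Let $E$ and $E'$ be complete, with the same cyclic objects. For cyclic $e$, let $\chi_e\colon R\to\Z$ be the homomorphism sending $G_e$ to $1$ and all other arrows to $0$. Then $\chi_e(\A_E)$, on the vertices with object $e$, describes a graph with exactly one cycle. So the left and right kernels of $\chi_e(\B_E)$ are infinite cyclic, with nonnegative generators $\xi_E$ and $\eta_E$.

\begin{definition}
An equivalence $\phi\colon\B_E\to\B_{E'}$ is \emph{positive} if $\xi_E\chi_e(\phi_1)=\xi_{E'}$ and $\chi_e(\phi_0)\eta_{E'}=\eta_E$ for every cyclic $e$. We write $E\approx E'$ if there is a positive equivalence with torsion in $\N$.
\end{definition}

The two equations always hold up to sign. Hence $\phi$ is positive whenever all $\chi_e(\phi_i)$ are nonnegative.

\section{Main results}

\begin{theorem}\label{thm:main}
Let $Y$ and $Y'$ be sofic shifts. The following are equivalent:
\begin{enumerate}
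\item $Y$ and $Y'$ are flow equivalent;
\item there is an isomorphism $\K(Y)\cong\K(Y')$ under which $E_Y\Meq E_{Y'}$;
\item there is an isomorphism $\K(Y)\cong\K(Y')$, matching the cyclic objects, under which $E_Y\approx E_{Y'}$.
\end{enumerate}
\end{theorem}

By \eqref{eq:stable}, condition (3) asks for invertible matrices $U,V$ over $\Z\K$, of a known size, with
\[
U(\B_{E_Y}\oplus1)V=1\oplus\B_{E_{Y'}},\qquad[UV]\in\N,
\]
subject to two sign conditions at each cyclic object. The geometric content of the theorem holds for any label category.

\begin{theorem}\label{thm:graphs}
Let $E$ and $E'$ be complete $\K$-graphs with the same cyclic objects. Then $E\Meq E'$ if and only if $E\approx E'$.
\end{theorem}

\begin{theorem}\label{thm:decide}
There is an algorithm which, given labelled graphs presenting two sofic shifts, decides whether the shifts are flow equivalent.
\end{theorem}

\subsection{Strategy of proof and structure of the paper}
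Section~\ref{sec:derived} shows that the moves preserve both the flow class and the invariant. Section~\ref{sec:invariance} shows that the invariant of $Y$ depends only on its flow class. The construction of moves from an algebraic equivalence takes four steps.
\begin{itemize}
\item[Step 1] In Section~\ref{sec:standard} we bring the graphs into a standard form.
\item[Step 2] In Section~\ref{sec:signed} we show that coefficients in $\I$ may be allowed to have either sign.
\item[Step 3] In Section~\ref{sec:cyclic} we use moves to make the equivalence congruent to the identity modulo $\I$.
\item[Step 4] In Section~\ref{sec:torsion} we realize the remaining equivalence, using the condition on its torsion.
\end{itemize}
Section~\ref{sec:proof} combines the steps, and Section~\ref{sec:applications} contains the algorithm and the applications.

\section{Derived moves and matrix moves}\label{sec:derived}

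Reversing (R) allows us to subdivide an edge along any factorization of its label. If $\A_E=DF$ and $\A_{E'}=FD$ with $D,F$ nonnegative, then both graphs are reductions of one bipartite graph. So in-splittings, out-splittings and passage to higher block graphs are move equivalences.

Let $g\colon i\to j$ be an edge with label $a$, where $i\ne j$. In-split $j$ so that one copy receives only $g$, and reduce that copy. This is the \emph{forward move} along $g$. It replaces $g$ by the paths of length two beginning with $g$, and replaces $\B_E$ by $(1+a\e_{ij})\B_E$. Its mirror image, the \emph{backward move}, gives $\B_E(1+a\e_{ij})$.

\begin{lemma}\label{lem:unroll}
Let $E'$ arise from $E$ by (U). Then elementary row and column operations between the indices $v$ and $v'$ carry $\B_{E'}$ to $\nu(s)^{-1}\B_E\oplus1$, where $\nu(s)^{-1}$ acts on row $v$. If $f=0$, then $\B_{E'}=\nu(s)^{-1}\B_E$.
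\end{lemma}

\begin{proof}
Put $\Sigma=1+s+\dots+s^{k-1}$, so that $\nu(s)^{-1}=f+(1-f)\Sigma$. Write row $v$ of $\B_E$ as $(1-s)\e_v-\rho$. Rows $v$ and $v'$ of $\B_{E'}$ are
\[
\e_v-\Sigma\rho-p\,\e_{v'}\qquad\text{and}\qquad(1-qsp)\e_{v'}-q\rho.
\]
Add $(1-\Sigma)p$ times the second to the first, which becomes $\e_v-\nu(s)^{-1}\rho-sp\,\e_{v'}$. Subtract $q$ times this from the second, which becomes $\e_{v'}-q\e_v$. Add $sp$ times this to the first, which becomes $\nu(s)^{-1}((1-s)\e_v-\rho)$. A column operation removes $-q\e_v$. The case $f=0$ is immediate.
\end{proof}

\begin{proposition}\label{prop:moves}
If $E\Meq E'$, then $X_E$ and $X_{E'}$ are flow equivalent. If moreover $E$ is complete, then $E'$ is complete with the same cyclic objects, and $E\approx E'$.
\end{proposition}

\begin{proof}
For (R), the shift $X_{E'}$ is the return map of $X_E$ to the vertices other than $v$. For (U), recode each maximal run $\ell^j$ together with the edge following it. If $j<k$, use a single new edge. Otherwise use the edge to $v'$, then $j-k$ turns of the new loop, then the new exit. Infinite runs are treated in the same way. The rule is local, and it preserves labels because $p(qsp)^{j-k}q=s^j$. So again $X_{E'}$ is a return map of $X_E$.

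These recodings preserve the types of periodic orbits. Condition (2) of completeness says that, for any two periodic orbits, every nonzero arrow between their types is read along an orbit running from the first to the second. The recodings preserve this as well, in both directions.

For (R), write $\A_E=\left(\begin{smallmatrix}A&a\\b&0\end{smallmatrix}\right)$, so that $\A_{E'}=A+ab$. The nonnegative pair $((1,a),(1,0))$ is an equivalence $\B_{E'}\to\B_E$ with torsion zero. For (U), Lemma~\ref{lem:unroll} gives an equivalence with torsion $\pm[\nu(s)]$. It is the identity under each $\chi_e$, since $o(v')$ is a proper retract.
\end{proof}

\section{Flow invariance}\label{sec:invariance}

\begin{lemma}\label{lem:complete}
For every window rule, $E_Y$ is complete. The periodic orbit $w^\infty$ has type $[w]^\omega$.
\end{lemma}

\begin{proof}
The idempotent label of a closed path along $w^\infty$ is the class of arbitrarily long subwords of $w^\infty$. So it and $[w]^\omega$ are factors of each other in $S(Y)$, and hence are isomorphic objects. In particular every object is a type.

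Let closed paths at two vertices have nonzero idempotent labels $f$ and $g$. High powers of them spell words $w_1uw_2$ and $w_1'u'w_2'$, where $u$ and $u'$ extend from the first window to the last. Thus $[u]=f$ and $[u']=g$. If $[z]=f[z]g\ne0$, then $w_1uzu'w_2'$ spells a path between the two vertices with label $[z]$.
\end{proof}

\begin{lemma}\label{lem:rules}
Any two window rules for $Y$ give graphs related by $\approx$.
\end{lemma}

\begin{proof}
Up to splittings, we may assume that both rules have length $2m$, that the first depends only on the first $m$ letters and has its window there, and that the second does the same with the last $m$ letters. Let $A,A'$ be the adjacency matrices. Let $r$ be the diagonal matrix whose entry at a word is $[W,W']$, where $W,W'$ are its two windows.

The pairs $(a,a')$ of square matrices with $ar=ra'$ form a ring $\mathcal E$, in which the pairs $(rK,Kr)$ form an ideal $\mathcal E_0$. For a path $\mu$, let $t_\mu$ be the pair formed by its two labels, placed in the entry given by its endpoints. By \eqref{eq:windows}, $t_\mu\in\mathcal E$. If $\mu$ has length at least $2m$, then the second window at its start precedes the first window at its end, so \eqref{eq:windows} gives $t_\mu\in\mathcal E_0$.

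The $t_\mu$ therefore span a nilpotent subring $\mathfrak n$ of $\mathcal E/\mathcal E_0$. By induction along the powers of $\mathfrak n$, the group $1+\mathfrak n$ is generated by the elements $1-t_\mu$. If $\mu$ is not closed, then $1-t_\mu$ is a pair of elementary matrices. If $\mu$ is closed, with labels $s$ and $s'$, then $1-t_\mu$ is congruent modulo $\mathcal E_0$ to the pair given by $\nu(s)$ and $\nu(s')$.

Since $(1-A,1-A')$ lies in $1+\mathfrak n$, there are an invertible pair $(U,U')\in\mathcal E$ with $[U],[U']\in\N$ and a matrix $K$ such that
\[
1-A=(1-rK)U,\qquad 1-A'=(1-Kr)U'.
\]
The map $(r,r)\colon1-rK\to1-Kr$ is an equivalence with torsion zero, because
\[
\mat{1-rK}r{-K}1=\mat1r01\mat10{-K}1.
\]
Composing it with $(1,U^{-1})$ and $(1,U')$ gives $(r,r)\colon1-A\to1-A'$. This is therefore an equivalence with torsion in $\N$, and it is positive since $r$ is nonnegative.
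\end{proof}

The choice of the equivalence with the skeleton only conjugates $\A_{E_Y}$ by a diagonal matrix of automorphisms, so it is irrelevant too.

Suppose $\mathcal F$ is a set of words of length two outside the language. A rule defined on the words avoiding $\mathcal F$ extends to all words: take the last occurrence of a member of $\mathcal F$ as the window. The additional vertices have zero object and are discarded. So we may add unused letters, and we may work with the paths of any graph whose edge shift contains $Y$.

\begin{proposition}\label{prop:invariance}
In Theorem~\ref{thm:main}, \textup{(1)} implies \textup{(3)}.
\end{proposition}

\begin{proof}
Flow equivalence of shift spaces is generated by conjugacies and by symbol expansions $a\mapsto a\bullet$ \cite{PS,BCE1}. Every conjugacy is a composition of bipartite codes \cite{Na}. It therefore suffices to compare $Y$ and $Z$ in the following situation. The shift $Z$ is contained in the edge shift of a graph $\Gamma$ with vertices $1$ and $2$ and no loop at $2$, and $Y$ is its return shift at $1$, with the first-return paths as letters. Indeed, a symbol expansion is of this form, and a bipartite code relates the two return shifts of such a $Z$.

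The categories are compared as in \cite{CS}. Every context in $Z$ of a closed path at $1$ extends to a context consisting of first-return paths. Hence spelling out letters embeds $S(Y)$ in $S(Z)$, with image consisting of zero and the classes of closed paths at $1$. A nonzero idempotent $[dw]$ at $2$, where $d$ is an edge, is isomorphic to the idempotent $[wd]^2$ at $1$. So $\K(Y)\cong\K(Z)$. The bijection between periodic orbits preserves types, and hence matches the cyclic objects.

Take a rule of length $m$ for $Y$. A path of length $2m+2$ in $\Gamma$ contains at least $m$ first-return paths. Applying the rule to the last $m$ of them defines a rule for $Z$. Subdivide each edge of $E_Y$ whose last letter has length two in $\Gamma$, and merge the new vertices that remember the same path of $\Gamma$. Here the first half of each such edge gets the identity label. Reducing the new vertices recovers $E_Y$. Now in-split repeatedly, always at a vertex remembering a shortest path, to lengthen its memory by one edge. This ends at the graph of the rule for $Z$. Proposition~\ref{prop:moves} and Lemma~\ref{lem:rules} give $E_Y\approx E_Z$.
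\end{proof}

\section{Standard form}\label{sec:standard}

From now on $\K$ and its set of cyclic objects are fixed, and are those of some complete graph.

\begin{definition}
A \emph{reservoir} in $E$ is a set $V_0$ of vertices, consisting of one vertex for each noncyclic object, such that:
\begin{enumerate}
\item the $V_0\times V_0$ block of $\A_E$ is twice the identity;
\item for $i\notin V_0$ and $r\in V_0$, every nonzero arrow $o(i)\to o(r)$ labels a path from $i$ to $r$ meeting $r$ only at its end, and the mirror image of this holds.
\end{enumerate}
A complete graph with a reservoir is in \emph{standard form} if every object occurs at a vertex outside $V_0$, and every cyclic object occurs at exactly one vertex.
\end{definition}

\begin{proposition}\label{prop:standard}
Every complete graph is move equivalent to one in standard form.
\end{proposition}

\begin{proof}
Finitely many first-return paths at a vertex can be turned into loops by forward moves along their proper prefixes. This changes only edges leaving that vertex, and removes no loops. We use this repeatedly.

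\emph{Producing identity loops.} Choose a periodic orbit of each noncyclic type. In a higher block graph these are disjoint simple cycles. Turn each into a loop, and unroll it if its label is not invertible. For each noncyclic $e$ we now have a vertex with object $e$ carrying a loop $\beta$ with invertible label.

Apply Lemma~\ref{lem:basic}(1) to a second orbit of type $e$. It gives a closed path at this vertex, with label $1_e$, which is not a power of $\beta$. So there is a first-return path $\alpha\ne\beta$ with invertible label. Turn $\alpha$ into a loop and subdivide it by a vertex with object $e$. The new vertex has the first-return paths $\beta^j\alpha$. Two of these have the same invertible label, and we turn them into loops $\alpha'$ and $\beta'$. Subdivide $\alpha'$ in the same way, by a vertex $b_e$. Infinitely many of the first-return paths $\beta'^j\alpha'$ at $b_e$ have label $1_e$. Turn three of them into loops.

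\emph{Eliminating vertices.} Let $v$ be a vertex with no invertibly labelled loop. We claim that $v$ can be removed at the cost of adding vertices whose objects are proper retracts of $o(v)$. Following Lazard's elimination procedure, give each loop at $v$ weight one, let weights add under concatenation, and repeatedly unroll a loop of least weight. Each step lowers the number of loops of that weight, so eventually all loops have large weight. Their labels are then long products of noninvertible endomorphisms, and so factor through proper retracts of $o(v)$. Subdivide the loops accordingly and reduce $v$. This proves the claim. The set of labels of paths between any two other old vertices has not changed.

Treat the objects in turn, each before its proper retracts. For noncyclic $e$, eliminate every vertex with object $e$ that has no closed path labelled $1_e$. For cyclic $e$, keep one vertex on the orbit of type $e$ and eliminate the others. Afterwards each vertex has a closed path labelled by the identity. By completeness, every nonzero arrow between the objects of two vertices labels a path between them.

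\emph{Splitting off the reservoir.} Out-split each $b_e$ into a vertex $r_e$, which takes two of the identity loops, and a vertex which takes the remaining edges. Let $V_0$ consist of the $r_e$. Then (1) holds. In any path, the third identity loop can be substituted for the other two. So every label of a path is realized by a path with no interior vertex in $V_0$, which gives (2).
\end{proof}

\section{Positive factorization}\label{sec:signed}

\begin{lemma}\label{lem:path}
Suppose $r$ has a loop labelled by the identity, and $a\ne0$ labels a path from $i\ne r$ to $r$ meeting $r$ only at its end. Then $(1+a\e_{ir})\B_E$ is the matrix of a graph move equivalent to $E$.
\end{lemma}

\begin{proof}
Put $U=1+a\e_{ir}$. Backward moves along the path, starting from its end, produce a matrix $\B_EV$ whose graph has an edge $i\to r$ labelled $a$. A forward move gives $U\B_EV$. Row $r$ of $\A_E-1$ is nonnegative, so $U\B_E$ is the matrix of a graph containing $E$. The same backward moves thus lead from $U\B_E$ to $U\B_EV$.
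\end{proof}

Call a square matrix $C$ \emph{semipositive} if every object occurs among its indices and $1-C$ is nonnegative modulo $\I$. An arrow $a$ is \emph{available} at $(i,j)$ if $a\in\I$, or if $a$ has a positive coefficient in $(1-C)_{ij}$. Adjoin indices $V_0$, one for each noncyclic object. For nonnegative $P$ and $Q$, put
\[
\widehat C(P,Q)=\mat1P01\mat C00{-1}\mat10Q1=\mat{C-PQ}{-P}{-Q}{-1}.
\]
If all coefficients of $P$ and $Q$ are large, this is the matrix of a graph with reservoir $V_0$, and every available arrow labels an edge in the corresponding position. Conversely, a graph with a reservoir and with all objects present outside it has this form. The matrix $C$ is then the Schur complement of the reservoir block.

By Lemma~\ref{lem:path} and its mirror image, enlarging $P$ or $Q$ in such a graph is a move equivalence. Any two choices have a common enlargement. So the move equivalence class depends only on $C$, and we denote it by $\cl C$.

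\begin{proposition}\label{prop:signed}
Let $C$ be semipositive. Each of the following operations, and its mirror image, preserves semipositivity and the class $\cl C$:
\begin{enumerate}
\item left multiplication by $1+a\e_{ij}$, where $i\ne j$ and $a$ is available at $(i,j)$;
\item replacing $C$ by $C\oplus1$, with any object at the new index;
\item left multiplication of row $i$ by $\nu(s)^{-1}$, where $s$ is available at $(i,i)$.
\end{enumerate}
In particular, all elementary operations with coefficients in $\I$ are allowed.
\end{proposition}

\begin{proof}
Take $P$ and $Q$ large.

(1) With $U=1+a\e_{ij}$, a forward move leads from $\widehat C(P,Q)$ to $\widehat{UC}(UP,Q)$.

(2) Choose an index $i$ with the desired object. Add a vertex $n$ with this object and an identity edge $n\to i$. Redirect into $n$ one edge of each label from each reservoir vertex to $i$. Reducing $n$ recovers the old graph, and $V_0$ is still a reservoir. Let $C^+$ be the new Schur complement. The backward move along $n\to i$ produces the old graph with an added sink. Hence
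\[
C^+(1+\e_{ni})=\mat C*01,
\]
with the entries of $*$ in $\I$. By (1), $\cl C=\cl{C^+}=\cl{C\oplus1}$.

(3) We may assume that $s$ is not invertible. Unroll a loop at $i$ labelled $s$. The set $V_0$ remains a reservoir: any arrow $a$ out of $o(v')$ equals $q(pa)$, and any arrow $b$ into $o(v')$ equals $(bq)p$. The operations of Lemma~\ref{lem:unroll} do not involve $V_0$, so they carry the new Schur complement to $\nu(s)^{-1}C\oplus1$. Their coefficients lie in $\I$, since $o(v')$ is noncyclic. Apply (1) and (2).
\end{proof}

\section{The cyclic part}\label{sec:cyclic}

Let $C$ be the Schur complement of a graph in standard form. There is one index for each cyclic object, so we can regard $C$ modulo $\I$ as an element of $R/\I$. It has the form
\[
\bar C=1-x-M,\qquad x=\sum_{e\text{ cyclic}}x_e,
\]
where $x_e\in G_e$ labels the unique invertible loop at the vertex with object $e$, and $M\in\J/\I$ is nonnegative. By completeness, $x_e$ generates $G_e$. We use a bar in the same way for other matrices.

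\begin{proposition}\label{prop:cyclic}
Let $E\approx E'$ be graphs in standard form, with Schur complements $C$ and $C'$. After operations from Proposition~\ref{prop:signed} on $C$ and $C'$, there is an equivalence $\phi\colon C\to C'$ with $\tau(\phi)\in\N$ and $\bar\phi_1=\bar\phi_0=1$.
\end{proposition}

\begin{proof}
The reservoir blocks contribute the same torsion on both sides. So there is a positive equivalence $\phi\colon C\to C'$ with torsion in $\N$.

First work modulo $\J$, in $\Z G_e$. There $(1-x_e)\phi_0=\phi_1(1-x_e')$, and positivity says that $\phi_0$ and $\phi_1$ have augmentation $1$. Write $x'_e=x_e^n$ with $n\geq1$. Then $\phi_0-\phi_1(1+\dots+x_e^{n-1})$ is a multiple of $\sum_{g\in G_e}g$. Taking augmentations gives $n\equiv1\pmod{|G_e|}$. So $x'_e=x_e$, and taking $n=1$ gives $\phi_0=\phi_1\in1+(1-x_e)\Z G_e$. After a homotopy, $\bar\phi_1\equiv\bar\phi_0\equiv1$ modulo $\J$.

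Put $\J_k=\J^k+\I$. An arrow has \emph{level} $k$ if it lies in $\J_k$ but not in $\J_{k+1}$. Its \emph{orbit} is the set of arrows $x^iax^j$, all of which have the same level. Call the arrows occurring in $M$, counted with multiplicity, the \emph{tokens} of $C$.

For a token $a$ of level $k$, Proposition~\ref{prop:signed} allows left multiplication by $1+a$, or by $\nu(a)^{-1}$ if $a$ is an endomorphism. Either matrix is congruent to $1+a$ modulo $\J_{k+1}$. This operation moves the token from $a$ to $ax$, and otherwise only creates tokens of higher level. The mirror operation moves it to $xa$. We transport $\phi$ along these operations, and its torsion stays in $\N$.

We prove by induction on $k$ that we can arrange both of the following: $\bar\phi_1\equiv\bar\phi_0\equiv1$ modulo $\J_{k+1}$, and every orbit of level at most $k$ contains tokens of both matrices. By Lemma~\ref{lem:basic}(3), this suffices. Assume the statement for $k-1$. In particular $M\equiv M'$ modulo $\J_k$.

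\emph{Creating tokens.} An arrow of level one labels a path, by completeness, and this path has exactly one edge with label in $\J$. So every orbit of level one contains tokens.

For $k\ge2$, an arrow of level $k$ is a product $ab$ of arrows of levels $k-1$ and $1$. Suppose $a$ and $b$ lie in different orbits. Choose a token $b'=x^ibx^j$, and bring a token in the orbit of $a$ to $ax^{-i}$. Moving it once more, by left multiplication, creates the token $abx^j$. If instead $b=x^iax^j$, bring a token to $s=ax^i$. Multiplication by $\nu(s)^{-1}$ creates $s^2x$, which lies in the orbit of $ab$.

Perform the same operations on $C$ and $C'$. They conjugate $\bar\phi_1$ and $\bar\phi_0$, so these remain congruent to $1$ modulo $\J_k$.

\emph{Removing level $k$.} Write $\bar\phi_1\equiv1-\alpha$ and $\bar\phi_0\equiv1+\beta$ modulo $\J_{k+1}$, with $\alpha$ and $\beta$ combinations of arrows of level $k$. The equation $C\phi_0=\phi_1C'$ gives
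\begin{equation}\label{eq:flow}
M'-M\equiv\alpha(x-1)+(x-1)\beta\pmod{\J_{k+1}}.
\end{equation}
Make each orbit of level $k$ into a directed graph, with arcs $a\to ax$ and $a\to xa$. This graph is strongly connected. Regard the coefficients of $a$ in $\alpha$ and $\beta$ as an integer flow on these two arcs. By \eqref{eq:flow}, the net inflow at each node is the number of tokens of $C'$ there minus the number of tokens of $C$.

Moving a token of $C$ along an arc lowers the flow on that arc by one, and moving a token of $C'$ raises it by one. Send a token of $C'$ around a closed walk until the flow is positive on every arc. Add an auxiliary node, with an arc to the position of each token of $C$ and an arc from the position of each token of $C'$. Counting the old arcs with multiplicity given by the flow, we obtain a connected balanced graph. An Euler circuit in it splits into one walk for each token of $C$. Moving the tokens along these walks makes the flow zero. Doing this in every orbit gives $\alpha=\beta=0$.
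\end{proof}

\section{Realizing the torsion}\label{sec:torsion}

\begin{lemma}\label{lem:generation}
Use an index set, ordered like $\mathbb N$, in which each object occurs infinitely often. An invertible matrix $W\equiv1\pmod\J$ with $[W]\in\N$ is stably a product of the following matrices and their inverses: $1+a\e_{ij}$ with $i\ne j$ and $a$ an arrow, where $a\in\J$ or $i<j$; and $\nu(s)$ at a single index.
\end{lemma}

\begin{proof}
Let $H$ be the group they generate. We may assume $[W]=0$, so that $W$ is a product of elementary matrices. Split their entries using Lemma~\ref{lem:basic}(3), and move the factors over $\prod\Z G_e$ to the right. The product of those factors is $1$. Thus $W$ is a product of conjugates $g=hFh^{-1}$, where $F$ is elementary with its entry in $\J$.

Take a later copy of the indices involved, and put $\beta=(F-1)h^{-1}$, which has entries in $\J$. The identity
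\[
\mat1h01\mat10\beta1=\mat10{\beta g^{-1}}1\mat g00{F^{-1}}\mat1{g^{-1}h}01
\]
shows that $g\oplus F^{-1}\in H$. Hence $g\in H$.
\end{proof}

\begin{lemma}\label{lem:W}
Let $C$ be semipositive. Let $W$ be an invertible matrix on some of its noncyclic indices, with $[W]\in\N$. Then $\cl{WC}=\cl C$.
\end{lemma}

\begin{proof}
The matrix $W\oplus W^{-1}$ is a product of elementary matrices over $\I$. So Proposition~\ref{prop:signed} gives
\begin{equation}\label{eq:whitehead}
\cl{WC}=\cl{C\oplus W}.
\end{equation}
Write $W\oplus1=g_m\cdots g_1$ as in Lemma~\ref{lem:generation}, on a finite index set $T$. Call $a\e_{ij}$, for $i,j\in T$, a \emph{position} if $a$ is an arrow outside $\I$ and either $a\in\J$ or $i<j$. Modulo $\I$, a product of positions is a position or zero, and long products vanish. The \emph{depth} of a position is the greatest length of a factorization into positions.

Let $D\equiv1-L\pmod\I$, where $L$ is a combination of all positions, with coefficients growing rapidly with the depth. Each partial product $g_l\cdots g_1$ is congruent to $1+\gamma$ for a combination $\gamma$ of positions, and
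\[
(1+\gamma)D\equiv1-(L-\gamma+\gamma L).
\]
The coefficient of a position in $\gamma L$ involves only coefficients of $L$ of smaller depth. So we can choose $L$ such that every position has a positive coefficient in all these matrices. Multiplication by each $g_l$ is then an operation from Proposition~\ref{prop:signed}, or the inverse of one. With \eqref{eq:whitehead} we obtain
\begin{equation}\label{eq:D}
\cl{C\oplus D}=\cl{C\oplus(W\oplus1)D}=\cl{C\oplus W\oplus D}.
\end{equation}

Applying operation (1) or (3) to a position of least depth in $L$ removes one occurrence of it and creates only deeper positions. So some product $g$ of such operations satisfies $gD\equiv1\pmod\I$. Only the class of $D$ modulo $\I$ has been specified, and we now take $D=g^{-1}$. The same operations remove $D$ from both ends of \eqref{eq:D}. This gives $\cl C=\cl{C\oplus W}$.
\end{proof}

\begin{proposition}\label{prop:last}
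Let $C$ and $C'$ be semipositive, each with exactly one index for every cyclic object. If $\phi\colon C\to C'$ is an equivalence with $\bar\phi_1=\bar\phi_0=1$ and $\tau(\phi)\in\N$, then $\cl C=\cl{C'}$.
\end{proposition}

\begin{proof}
Denote the cyclic indices by $c$. The $(c,c)$ block of $\phi_1$ is $1-\alpha\beta$, where the product passes through noncyclic indices. Stabilize $C$, $C'$ and $\phi$ by these indices. A row operation with $\alpha$ and a column operation with $\beta$ turn this block into $1$. Further operations clear the remaining entries in the rows and columns $c$.

All these operations have coefficients in $\I$. They are effected by row operations on $C$ and $C'$, which leave $\phi_0$ unchanged. Treat $\phi_0$ in the same way, using column operations on $C$ and $C'$. We may thus assume that $\phi_i=1\oplus\psi_i$.

Let $n$ and $n'$ be the noncyclic indices of $C$ and $C'$. The chain map equation now says
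\[
C_{cc}=C'_{cc},\quad C_{cn}\psi_0=C'_{cn'},\quad C_{nc}=\psi_1C'_{n'c},\quad C_{nn}\psi_0=\psi_1C'_{n'n'}.
\]
Cancelling the two identity blocks in the cone of $\phi$ shows that $\psi\colon C_{nn}\to C'_{n'n'}$ is an equivalence. Let $W=W_\psi$, with second row $(-\sigma,h)$. Stabilize $C'$ by the indices $n$. Elementary operations over $\I$, followed by left multiplication by $1\oplus W$, give
\[
\begin{pmatrix}C_{cc}&0&C'_{cn'}\\0&1&0\\C'_{n'c}&0&C'_{n'n'}\end{pmatrix}
\longrightarrow
\begin{pmatrix}C_{cc}&C_{cn}&0\\0&1&-\psi_0\\C'_{n'c}&0&C'_{n'n'}\end{pmatrix}
\longrightarrow
\begin{pmatrix}C_{cc}&C_{cn}&0\\C_{nc}&C_{nn}&0\\hC'_{n'c}&-\sigma&1\end{pmatrix}.
\]
Column operations over $\I$ turn the last matrix into $C\oplus1$. The resulting isomorphism from $C\oplus1$ to the stabilization of $C'$ represents $\phi$, so $[W]=\tau(\phi)\in\N$. Lemma~\ref{lem:W} and Proposition~\ref{prop:signed} finish the proof.
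\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
One direction is Proposition~\ref{prop:moves}. Suppose $E\approx E'$. By Propositions~\ref{prop:standard} and~\ref{prop:moves}, we may assume that both graphs are in standard form. Their move equivalence classes are $\cl C$ and $\cl{C'}$, where $C$ and $C'$ are the Schur complements. These classes are equal by Propositions~\ref{prop:cyclic} and~\ref{prop:last}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:invariance} gives (1)$\Rightarrow$(3). Lemma~\ref{lem:complete} and Theorem~\ref{thm:graphs} give (3)$\Rightarrow$(2). Since $X_{E_Y}$ is conjugate to $Y$, Proposition~\ref{prop:moves} gives (2)$\Rightarrow$(1).
\end{proof}

\section{Applications and further results}\label{sec:applications}

\subsection{Comparison and decidability}
As in \cite{BSt}, we use the algorithms of Grunewald and Segal \cite{GS}. They decide whether two vectors lie in the same orbit of an explicitly given arithmetic group, and compute generators of such a group. We also use the algorithm of \cite{BCNS}, which computes a finite presentation of the unit group of an order in a semisimple $\mathbb Q$-algebra.

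\begin{lemma}\label{lem:K1}
From $\K$ one can compute a finite presentation of the abelian group $K_1(R)/\N$, and the class in it of any given invertible matrix.
\end{lemma}

\begin{proof}
Let $\mathfrak r$ be the intersection of $R$ with the radical of $\mathbb Q\otimes R$. Then $\GL_3(R)$ is an extension of $\GL_3(R/\mathfrak r)$ by the finitely generated nilpotent group $1+M_3(\mathfrak r)$. The quotient has a computable presentation by \cite{BCNS}, and the kernel has one by filtering with powers of $\mathfrak r$. So we can present $\GL_3(R)$.

The ring $R$ is finitely generated as an abelian group and so has stable rank at most two. Hence $K_1(R)=\GL_3(R)/E_3(R)$ \cite{Va}. Add the elementary generators and the finitely many $\nu(s)$ as relators. To find the class of a matrix, search for a stable elementary equivalence with a word in the generators.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decide}]
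The syntactic semigroups, the label categories, and the graphs $E_Y$ and $E_{Y'}$ are computable. An object $e$ is cyclic exactly when it is not a proper retract and the edges labelled by automorphisms of $e$ form just one cycle. There are finitely many isomorphisms of label categories, so we may fix one matching the cyclic objects.

Let $\mathcal O$ be the ring of square matrices indexed by the disjoint union of the two vertex sets. By \eqref{eq:stable}, every equivalence is represented by a pair $(\phi_1,\phi_0)\in\mathcal O^\times\times\mathcal O^\times$ with
\[
(\B_{E_Y}\oplus1)\phi_0=\phi_1(1\oplus\B_{E_{Y'}}).
\]
By \cite{GS} we can decide whether such a pair exists, find one if so, and compute generators for the automorphism group of $\B_{E_Y}\oplus1$. The solutions form a coset of this group.

Let $c$ be the number of cyclic objects. The torsion and the signs in the definition of positivity map this coset onto a coset of a subgroup of
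\[
K_1(R)/\N\times\{\pm1\}^{2c}.
\]
By Lemma~\ref{lem:K1} we can compute the image and test whether it contains the identity. This decides condition (3) of Theorem~\ref{thm:main}.
\end{proof}

\subsection{Shifts of finite type}
For the edge shift of a graph, $\K(Y)$ is the poset of irreducible components with zero arrows adjoined. The ring $R$ is its incidence algebra, and $\N=0$. Theorem~\ref{thm:main} then takes the form of the block matrix classification of \cite{Bo,BH}. For an irreducible graph other than a cycle, $R=\Z$ and $K_1(R)=\{\pm1\}$. The invariant reduces to the Bowen--Franks group and the sign of $\det(1-A)$, which is Franks' theorem.

\subsection{The $C^*$-algebras of sofic shifts}
Let $Y^+$ be the one-sided shift of $Y$, and $\mathcal O_Y$ its $C^*$-algebra, which contains $C(Y^+)$. Brix and Carlsen \cite{BC} show that two sofic shifts with effective groupoids are flow equivalent if and only if the pairs $(\mathcal O_Y\otimes\mathbb K,\,C(Y^+)\otimes c_0)$ are isomorphic. Theorems~\ref{thm:main} and~\ref{thm:decide} therefore give the following.

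\begin{corollary}
Let $Y$ and $Y'$ be sofic shifts whose groupoids are effective. There is a $*$-isomorphism $\mathcal O_Y\otimes\mathbb K\to\mathcal O_{Y'}\otimes\mathbb K$ carrying $C(Y^+)\otimes c_0$ onto $C(Y'^+)\otimes c_0$ if and only if the equivalent conditions of Theorem~\ref{thm:main} hold. The existence of such an isomorphism is decidable.
\end{corollary}

\end{document}
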